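# A local law and complete eigenvector delocalization for Erdős–Rényi graphs down to constant degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that each bulk Green function entry of $G(N,d/N)$ is within $t$ of its semicircle value, except with probability $C\exp(-ct^2\min\{d,N\eta\})$. We obtain the optimal bound $\|u\|_\infty^2\le C\log N/N$ for bulk eigenvectors down to the connectivity threshold. For large *constant* $d$, we show that $\|u\|_\infty\le N^{-1/2+\varepsilon}$ for every bulk eigenvector whose eigenvalue avoids a deterministic set of vanishing measure. We also prove a local law for large constant $d$, at almost every bulk energy and on every scale $1/N\ll\eta\ll1$.

## 1. Results

Let $A$ be the adjacency matrix of $G(N,p)$, with $d=Np\in[1,\sqrt N]$. Put
$$H=A/\sqrt d,\qquad G(z)=(H-z)^{-1},\qquad s_N(z)=N^{-1}\operatorname{Tr}G(z).$$
Let $m(z)$ be the solution of $m^2+zm+1=0$ with $\operatorname{Im}m>0$. Fix $\kappa\in(0,1)$ and set
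$$\mathbf D=\{z=E+i\eta:\ |E|\le2-\kappa,\ 0<\eta\le1\}.$$
A *bulk eigenvector* is a unit eigenvector of $H$ with eigenvalue in $[-2+\kappa,2-\kappa]$. Constants depend only on $\kappa$ unless stated otherwise.

### Previous work

He, Knowles and Marcozzi [HKM], extending [EKYY], proved an entrywise local law for $d\ge C\log N$. Their bound on $\max_{x,y}|G_{xy}-\delta_{xy}m|$ is of order
$$\Big(\frac{\log N}d\Big)^{1/4}+\frac{\log N}{(N\eta)^{1/6}}+\frac{\log N}{\sqrt d\,\log(N\eta)}+\frac{\sqrt d}{(N\eta)^{1/4}}.\tag{1.1}$$

Alt, Ducatez and Knowles proved local laws for $\eta\ge N^{-1+\varepsilon}$, and the bound $\|u\|_\infty\le N^{-1/2+\varepsilon}$. Their results hold for $d\gg\sqrt{\log N}$ in the bulk away from $0$ [ADK1], and for $d\ge(1+\varepsilon)\log N$ in the whole bulk [ADK2]. Below $\sqrt{\log N}$, some bulk eigenvectors away from $0$ are localized.

Henheik and Knowles [HK] proved an optimal local law and the optimal bound $\|u\|^2_\infty\le C\log N/N$, in isotropic form, for $d\ge C(\log N)^2$. They left open whether optimal delocalization persists down to $d\asymp\log N$.

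For large constant $d$, Jung and Lee [JL] found an eigenbasis in which most vectors have small sup norm. Arras and Bordenave [AB] showed that the limiting tree has absolutely continuous spectrum. Fixed-degree local laws are known for random regular graphs [BHY, HY]. To my knowledge, neither a local law near the scale $1/N$ nor complete delocalization was known for Erdős–Rényi graphs of constant degree.

### New results

**Theorem 1 (entrywise law at all degrees and scales).** For all $z\in\mathbf D$, all vertices $x,y$ and all $0<t\le1$,
$$\mathbb P\big(|G_{xy}(z)-\delta_{xy}m(z)|>t\big)\le C\exp\big(-ct^2\min\{d,N\eta\}\big).$$

In particular, if $\min\{d,N\eta\}\ge C_D\log N$, then with probability at least $1-N^{-D}$,
$$\max_{x,y}|G_{xy}-\delta_{xy}m|\le C_D\Big(\sqrt{\frac{\log N}d}+\sqrt{\frac{\log N}{N\eta}}\Big).$$
This replaces (1.1) in the bulk. At $d\asymp\log N$ it lowers the smallest scale from $e^{c\sqrt{\log N}}/N$ to $C\log N/N$. The order $d$ in the exponent is sharp, since $x$ is isolated with probability about $e^{-d}$.

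**Theorem 2 (optimal delocalization down to the connectivity threshold).** Fix $\varepsilon>0$ and let $d\ge(1+\varepsilon)\log N$. With probability $1-o(1)$, every bulk eigenvector satisfies $\|u\|_\infty^2\le C_\varepsilon\log N/N$.

For smaller $d$, small subgraphs carry localized eigenvectors. Their eigenvalues turn out to be the only obstruction. Let $\mathcal R_k$ be the set of numbers $\lambda/\sqrt d$, where $\lambda$ is an adjacency eigenvalue of a connected graph with $j\le k$ vertices and at most $j+2$ edges. There are at most $4^j$ unlabelled trees on $j$ vertices, so
$$|\mathcal R_k|\le\sum_{j\le k}j^74^j\le C5^k.\tag{1.2}$$

**Theorem 3 (complete delocalization at constant degree).** There are constants $d_0,C_0$ such that the following holds for $d_0\le d\le2\log N$. Let $k_0=\lceil C_0\log N/d\rceil$ and $\mathcal R=\mathcal R_{k_0}$, so that $|\mathcal R|\le CN^{C/d}$. With probability $1-O(1/N)$, every bulk eigenvector $u$, with eigenvalue $\lambda$, satisfies
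$$\|u\|_\infty\le\frac{C\log N}{\sqrt N\,\operatorname{dist}(\lambda,\mathcal R)}.\tag{1.3}$$
Moreover, let $\varepsilon\in(0,1)$ and $d_1(\varepsilon)\le d\le2\log N$. With probability $1-o(1)$, at least $(1-\varepsilon)N$ vectors of every orthonormal eigenbasis satisfy $\|u\|_\infty\le N^{-1/2+\varepsilon}$.

For $d\gg\sqrt{\log N}$ the set $\mathcal R$ lies in an $o(1)$-neighbourhood of $0$. So in that range (1.3) recovers the delocalization of [ADK1], with $\log N$ in place of $N^\varepsilon$.

For fixed $d$ and fixed $z$ with $\operatorname{Im}z>0$, the limit $s_d(z)=\lim_N\mathbb Es_N(z)$ exists [BL]. The limiting measure has a dense set of atoms [S], so some energies must be excluded. Call $E$ *nonresonant* if $\inf_k6^k\operatorname{dist}(E,\mathcal R_k)>0$. By (1.2), almost every $E$ is nonresonant.

**Theorem 4 (local law at constant degree).** Fix $d\ge d_0$ and a nonresonant $E$ with $|E|\le2-\kappa$. Then $s_d(E+i0)$ exists, is finite, and has positive imaginary part. Whenever $\eta_N\to0$ and $N\eta_N\to\infty$,
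$$\mathbb E\,|s_N(E+i\eta_N)-s_d(E+i0)|\to0.$$

We treat only the bulk of the Erdős–Rényi graph. The spectral edge and general entry laws, covered in [HKM], and the isotropic bounds of [HK] are not addressed.

### Method

As in [EKYY, HKM], we start from Schur's formula. We use the dyadic induction on scales of [BKY], and the idea from [ADK1] of controlling only typical vertices. The induction runs on empirical averages alone. A variant of Chatterjee's Stein method [C] concentrates these averages at speed $N\eta$ even when $d$ is bounded. A counting argument then shows that a column of $G$ cannot be large on a big connected set. So a large entry forces a resonance with a small subgraph.

## 2. Tools

Throughout, $z\in\mathbf D$, $M=N\eta$ and $n=\min\{d,M\}$. We assume that $n$ exceeds a large constant, since Theorem 1 is otherwise trivial. Put
$$\alpha=\min\{\tfrac1{28},\tfrac18\inf_{\mathbf D}\operatorname{Im}m\},\qquad K=12/\alpha.$$

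Besides the inequalities of Chernoff, Hoeffding and Bernstein, we use the following [BLM, RV].

- An $\ell$-Lipschitz real function $F$ of a standard Gaussian vector satisfies $\operatorname{Var}F\le\ell^2$ and $\mathbb Ee^{s(F-\mathbb EF)}\le e^{s^2\ell^2/2}$.
- (Talagrand) A convex $\ell$-Lipschitz function $F$ of independent $[0,1]$-valued variables satisfies $\|F-\mathbb EF\|_r\le C\ell\sqrt r$.
- (Hanson–Wright) For a vector $\epsilon$ of independent uniform signs and a matrix $X$ with zero diagonal, $\mathbb P(|\epsilon^TX\epsilon|>t)\le4\exp(-c\min\{t^2/\|X\|_{HS}^2,\ t/\|X\|\})$.

### Resolvent identities

For $S\subset[N]$, let $H^S$ be the minor with $S$ removed, and let $G^S$ be its resolvent. Let $\mathcal F_S=\sigma(H^S)$, and let $\mathbb E_S,\mathbb P_S$ denote conditioning on $\mathcal F_S$. We write $x$ for $\{x\}$. The following facts also apply to minors.

The Ward identity is $\sum_l|G_{jl}|^2=\operatorname{Im}G_{jj}/\eta$. With $B=A_{S^c,S}$, Schur's formula reads $(G_{SS})^{-1}=H_{SS}-z-d^{-1}B^TG^SB$. Setting $\Gamma_S=d^{-1}B^T(\operatorname{Im}G^S)B$, we get
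$$\operatorname{Im}G_{SS}=G_{SS}^*(\eta+\Gamma_S)G_{SS},\qquad\|G_{SS}\|\le1/\lambda_{\min}(\Gamma_S).\tag{2.1}$$
With $a=(A_{jx})_{j\ne x}$ and $\Sigma_x=d^{-1}a^TG^xa$,
$$G_{xx}=-\frac1{z+\Sigma_x},\qquad G_{xy}=-\frac{G_{xx}}{\sqrt d}\sum_ja_jG^x_{jy}\quad(y\ne x).\tag{2.2}$$

Since $G_{jj}-G^x_{jj}=G_{jx}^2/G_{xx}$, the Ward identity gives $\sum_{j\ne x}|G_{jj}-G_{jj}^x|\le1/\eta$. Write $\langle f\rangle^S=N^{-1}\sum_{j\notin S}f(G^S_{jj})$ and $\langle f\rangle=\langle f\rangle^\emptyset$. If $f$ is 1-Lipschitz and $|f(0)|\le1$, then
$$|\langle f\rangle-\langle f\rangle^S|\le3|S|/M.\tag{2.3}$$

We have $\|\partial_\eta G_{SS}\|\le\|\operatorname{Im}G_{SS}\|/\eta$, and $\operatorname{Im}G_{jj}/\eta$ decreases in $\eta$. Hence, for $L\ge1$,
$$\|G_{SS}(z)\|\le L\|G_{SS}(E+iL\eta)\|,\qquad\operatorname{Im}G_{jj}(z)\ge L^{-1}\operatorname{Im}G_{jj}(E+iL\eta).\tag{2.4}$$

Finally, a unit eigenvector $u$ with eigenvalue in $[E-\eta,E+\eta]$ satisfies
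$$|u(x)|^2\le2\eta|G_{xx}(z)|.\tag{2.5}$$

### Three lemmas

**Lemma 5.** Let $Z,Z_x,Y_x$ and $R_x\ge0$ be bounded real random variables, with $Z_x,R_x$ measurable for $\mathcal F_x$. Let $b,b',\delta\ge0$. Suppose that $Z\le N^{-1}\sum_xY_x$ and $|Z-Z_x|\le\delta$. Suppose also that on $\{Z_x>0\}$,
$$\mathbb E_xY_x\le b+R_x,\qquad\mathbb E_x|Y_x-b|\le b'.$$
Then for $r\ge2$,
$$\|(Z-b)_+\|_r\le C\big(\sqrt{b'r\delta}+r\delta+\max_x\|R_x\|_r\big).$$

*Proof.* Put $F(s)=(s-b-\delta)_+^{r-1}$, $V=(Z-b-\delta)_+$, $v=\|V\|_r$ and $R=\max_x\|R_x\|_r$. Then
$$v^r\le\mathbb E(Z-b)F(Z)\le N^{-1}\sum_x\mathbb E(Y_x-b)F(Z).$$
Split $F(Z)$ into the $\mathcal F_x$-measurable term $F(Z_x-\delta)\le V^{r-1}$ and a nonnegative remainder. The remainder is at most
$$F(Z_x+\delta)-F(Z_x-\delta)\le2r\delta(V+2\delta)^{r-2}.$$
Both $F(Z_x\pm\delta)$ vanish unless $Z_x>0$. Conditioning on $\mathcal F_x$ and applying Hölder's inequality gives
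$$v^r\le Rv^{r-1}+2b'r\delta(v+2\delta)^{r-2}.$$
So either $v\le2r\delta$, or $v^2\le Rv+2eb'r\delta$. ∎

**Lemma 6.** Let $W$ be a real symmetric matrix with $0\le W\le1/\eta$ and $\sum_j\min\{W_{jj},1\}\ge\alpha N$. Let $B$ have independent Bernoulli($p$) entries, and let $w$ be a real unit vector. Then $\Theta=d^{-1}\langle Bw,WBw\rangle$ satisfies
$$\mathbb P(\Theta\le1/K)\le2e^{-\alpha n/24}.$$

*Proof.* Let $\lambda=n/d\le1$, and let $X$ be a centred Gaussian vector with covariance $\lambda W$. We have $|1-p+pe^{is}|\le e^{-p(1-p)(1-\cos s)}$. Therefore
$$\mathbb Ee^{-n\Theta/2}=\mathbb Ee^{i\langle X,Bw\rangle}\le\mathbb Ee^{-F^2},\qquad F=\Big(\frac{p(1-p)}2\sum_{j,y}|1-e^{iX_jw_y}|^2\Big)^{1/2}.$$
As a function of a standard Gaussian vector, $F$ has squared Lipschitz constant at most $p\lambda/(2\eta)\le1/2$. By subadditivity of $s\mapsto1-e^{-s}$,
$$\mathbb EF^2\ge\frac p2\sum_j(1-e^{-\lambda W_{jj}/2})\ge\frac{\alpha n}6.$$
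Now use $F^2\ge F\,\mathbb EF-(\mathbb EF)^2/4$ and Gaussian concentration. This gives
$$\mathbb Ee^{-F^2}\le e^{-(\mathbb EF)^2/2}\le e^{1/4-\alpha n/12}.$$
Markov's inequality concludes the proof. ∎

Let $1\le|S|\le d$ and $g=G^S$. Put
$$\rho=\rho_S=1+N^{-1/2}\|(H^S-\sqrt d)\mathbf 1\|,\qquad R_S=\rho M^{-1/2}+\rho^2/M.$$
The variance of a binomial gives $\mathbb E\rho\le C$. Also $\rho$ is a convex $\sqrt{2/d}$-Lipschitz function of the edge indicators. Hence $\|\rho\|_r\le C(1+\sqrt{r/d})$, and
$$\mathbb P(\rho>C)\le e^{-d},\qquad\|R_S\|_r\le C(\sqrt{r/M}+r/M).\tag{2.6}$$

Call an $\mathcal F_S$-measurable set $U\subset S^c$ *admissible* if $|S^c\setminus U|\le N/d$ and $\sum_{j\in U}|g_{jj}|\le(K+1)N$. Let $a$ be a Bernoulli($p$) vector independent of $\mathcal F_S$, and put $\xi_j=a_j-p$. With all indices in $U$, write
$$\mathcal O:=\frac1d\sum_{j\ne l}a_ja_lg_{jl}=Q+\sum_j\xi_j\zeta_j+\Pi,$$
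where
$$Q=\frac1d\sum_{j\ne l}\xi_j\xi_lg_{jl},\qquad\zeta_j=\frac2N\sum_{l:\,l\ne j}g_{jl},\qquad\Pi=\frac d{N^2}\sum_{j\ne l}g_{jl}.$$

**Lemma 7.** If $U$ is admissible, then
$$\mathbb E_S|Q|^2\le\frac CM,\qquad p\sum_j|\zeta_j|^2\le\frac{C\rho^2}M,\qquad|\Pi|\le CR_S.$$
Consequently $\mathbb E_S|\mathcal O|\le CR_S$. If $U$ is admissible or $U=S^c$, then for every $j\notin S$,
$$N^{-1}|(g\mathbf 1_U)_j|\le C\rho\sqrt{(1+|g_{jj}|)/(dM)}.\tag{2.7}$$

*Proof.* The Ward identity gives $\mathbb E_S|Q|^2\le2N^{-2}\sum_{j\in U}\sum_l|g_{jl}|^2\le C/M$.

Let $P$ be the spectral projection of $H^S$ onto $(-\infty,\sqrt d/2]$. Then $\|g(1-P)\|\le4/\sqrt d$ and $\|P\mathbf 1\|\le2(\rho-1)\sqrt{N/d}$. Thus $\|P\mathbf 1_U\|\le2\rho\sqrt{N/d}$. Splitting $\mathbf 1_U$ along $P$ and $1-P$ gives
$$\|g\mathbf 1_U\|\le\frac{C\rho\sqrt{N/d}}\eta,\qquad|\mathbf 1_U^Tg\mathbf 1_U|\le\frac{4\rho^2N}{d\eta}+\frac{4N}{\sqrt d}.$$
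The same splitting, with the Ward identity for row $j$, gives (2.7).

It remains to remove the diagonal terms. They contribute at most $CpN^{-2}\sum_U|g_{jj}|^2\le C/M$ to $p\sum|\zeta_j|^2$. They contribute at most $Cp\le CM^{-1/2}$ to $\Pi$. ∎

## 3. Most diagonal entries are close to $m$

Let $\phi(w)=\min\{(|w|-K)_+,d\}$, and define
$$\Lambda=\langle\min\{|\cdot-m|,d\}\rangle,\qquad\gamma=\langle\phi\rangle,\qquad\tau=\langle\min\{\operatorname{Im}\cdot,1\}\rangle,\qquad\omega=\inf_{\eta\le\eta'\le1}\tau(E+i\eta').$$
A superscript $S$ denotes the same quantity for $G^S$. All four quantities obey (2.3). If $\gamma^S\le1$, then
$$U_0=\{j\notin S:|G^S_{jj}|\le K+d\}$$
is admissible, and $|S^c\setminus U_0|\le N\gamma^S/d$.

**Proposition 8.** There is a constant $C_1$ such that
$$\mathbb P(\Lambda>t)\le Ce^{-ct^2M}\quad\text{for }C_1n^{-1/2}\le t\le1,\qquad\mathbb P(\omega<2\alpha)\le Ce^{-cM}.$$

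*Proof.* In Steps 1–3, let $C'n^{-1/2}\le t\le\alpha/2$, with $C'$ large.

*Step 1: large entries are rare.* On $\{\omega^x\ge\alpha\}$, apply Lemma 6 to $W=\operatorname{Im}G^x(E+iL\eta)$. With (2.2) and (2.4), it gives
$$\mathbb P_x(|G_{xx}|>KL)\le2e^{-c\min\{d,LM\}}\qquad(L\ge1).\tag{3.1}$$
If $L\eta>1$, the event in (3.1) is empty. Integrating (3.1) gives $\mathbb E_x\phi(G_{xx})\le Ce^{-cn}$.

Apply Lemma 5 with
$$Z=\min\{\gamma,\omega-\alpha\},\qquad Z_x=\min\{\gamma^x,\omega^x-\alpha\},\qquad Y_x=\phi(G_{xx}),$$
and with $\delta=3/M$, $b=Ce^{-cn}$, $b'=C$, $R_x=0$. Markov's inequality with $r=ct^2M$ gives
$$\mathbb P(\omega\ge2\alpha,\ \gamma>t)\le e^{-ct^2M}.\tag{3.2}$$

*Step 2: a truncated self-consistent equation.* Let $\theta(w)=w$ for $|w|\le K$, and $\theta(w)=K^2/\bar w$ otherwise. This map is 1-Lipschitz, is bounded by $K$, and preserves the upper half-plane. It satisfies
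$$\min\{|w-\theta(w)|,d\}\le2\phi(w).\tag{3.3}$$
The map $\Psi(w)=\theta(-1/(z+w))$ is $K^2$-Lipschitz. Put
$$\sigma=\langle\theta\rangle,\qquad Y_x=|\theta(G_{xx})-\Psi(\sigma)|,\qquad D=N^{-1}\sum_xY_x.$$
As in (2.3), the analogue $D^x$ for $G^x$ satisfies $|D-D^x|\le C/M$. Since $\theta(G_{xx})=\Psi(\Sigma_x)$,
$$Y_x\le C\min\{1,|\Sigma_x-\sigma^x|\}+C/M.$$

Suppose $\gamma^x\le1$, and take $g=G^x$ and $U=U_0$. All neighbours of $x$ lie in $U$, except with conditional probability at most $\gamma^x$. When they do,
$$\Sigma_x=\frac1d\sum_ja_j\theta(g_{jj})+\Delta+\mathcal O,\qquad\Delta=\frac1d\sum_ja_j\big(g_{jj}-\theta(g_{jj})\big).\tag{3.4}$$
The first sum has conditional mean $\sigma^x$ and variance at most $K^2/d$. By (3.3), $\mathbb E_x\min\{1,|\Delta|\}\le2\gamma^x$. With Lemma 7 we obtain, for some $C_2\ge1$,
$$\mathbb E_xY_x\le C_2(\gamma^x+d^{-1/2}+R_{\{x\}}).$$

Apply Lemma 5 to $Z=\min\{D,\,2t-8C_2\gamma\}$ and its analogue $Z_x$. On $\{Z_x>0\}$ we have $C_2\gamma^x\le t/4$, so we may take $b=t/2$. With (2.6) and $r=ct^2M$, this gives
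$$\mathbb P\big(D>t,\ \gamma<t/(8C_2)\big)\le e^{-ct^2M}.\tag{3.5}$$

*Step 3: stability.* Suppose $\omega\ge2\alpha$, $\gamma\le t$ and $D\le t$. By (3.3), $\operatorname{Im}\sigma\ge\tau-2\gamma\ge\alpha$. Hence $\Psi(\sigma)=-1/(z+\sigma)$. Since $|\sigma-\Psi(\sigma)|\le D$,
$$|\sigma-m|\,|\sigma-1/m|=|\sigma^2+z\sigma+1|\le Ct.$$
As $\operatorname{Im}(1/m)<0$, the second factor is at least $\alpha$. So $|\sigma-m|\le Ct$, and
$$\Lambda\le D+|\Psi(\sigma)-m|+2\gamma\le Ct.$$
Combining (3.2) and (3.5), and rescaling $t$, we get
$$\mathbb P(\omega\ge2\alpha,\ \Lambda>t)\le Ce^{-ct^2M}\qquad(C_1n^{-1/2}\le t\le1).\tag{3.6}$$

*Step 4: induction on scales.* Let $\eta_i=2^i\eta$ for $0\le i\le J$, where $\eta_J\in(1/2,1]$. For $\eta'\in[1/2,1]$, Jensen's inequality gives
$$\operatorname{Im}G_{jj}(E+i\eta')\ge\frac{\eta'}{\|(H-E-i\eta')e_j\|^2}\ge\frac1{2(\deg(j)/d+5)}.$$
The average degree is at most $2d$, except with probability $e^{-cN}$. In that case Jensen's inequality again gives $\omega(\eta_J)\ge1/14\ge2\alpha$.

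Suppose $\omega(\eta_i)\ge2\alpha$ and $\Lambda(\eta_i)\le4\alpha$. Then $\tau(\eta_i)\ge\operatorname{Im}m-\Lambda\ge4\alpha$, and (2.4) gives $\omega(\eta_{i-1})\ge2\alpha$. By (3.6),
$$\mathbb P(\omega(\eta)<2\alpha)\le e^{-cN}+C\sum_ie^{-c2^iM}\le Ce^{-cM}.$$
Together with (3.6), this proves the proposition. ∎

## 4. Proof of Theorem 1

Let $|S|\le\alpha M/6$ and $j\notin S$. By Proposition 8 and (2.3), $\tau^{S\cup j}(E+iL\eta)\ge\alpha$ except with probability $Ce^{-cLM}$, provided $L\eta\le1$. The argument for (3.1) therefore gives
$$\mathbb P(|G^S_{jj}|>KL)\le Ce^{-c\min\{d,LM\}}\quad(L\ge1),\qquad\mathbb E\gamma^S\le Ce^{-cn}.\tag{4.1}$$
We first extend this bound to blocks.

**Lemma 9.** There are constants $c_1,K_1$ such that, for $x\notin S$, $|S|\le c_1n$ and $L\ge1$,
$$\mathbb P(\|G^x_{SS}\|>K_1L)\le Ce^{-c\min\{d,LM\}}.$$

*Proof.* By (2.4), it suffices to treat $L=1$. Let $k=|S|$, $T=S\cup x$, $B=A_{T^c,S}$ and $\Gamma=d^{-1}B^T(\operatorname{Im}G^T)B$. Here $G^T$ is the resolvent with $T$ removed.

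Let $\Omega=\{\tau^T\ge\alpha,\ \gamma^T\le1,\ \rho_T\le C\}\in\mathcal F_T$. Let $\Omega'$ be the event that all neighbours of $S$ in $T^c$ lie in the set $U_0$ for $G^T$. By (2.6) and (4.1), $\Omega\cap\Omega'$ fails with probability at most $Ce^{-cn}$. Hadamard's inequality, the independence of the columns of $B$, and Lemma 7 give
$$\mathbb E\big[\mathbf 1_{\Omega\cap\Omega'}\det(1+\Gamma)\big]\le C^k.$$

Put $K_1=16K$ and $\mathcal E=\Omega\cap\Omega'\cap\{\lambda_{\min}(\Gamma)\le1/K_1\}$. On $\mathcal E$, let $w_0$ be a unit eigenvector for $\lambda_{\min}(\Gamma)$. The ellipsoid $w_0+\{v:\langle v,(1+\Gamma)v\rangle\le1/K_1\}$ is contained in
$$\{w\in\mathbb R^k:\ \tfrac12\le|w|\le\tfrac32,\ \langle w,\Gamma w\rangle\le|w|^2/K\}.$$
Compare volumes, take expectations, and apply Lemma 6 to each $w$. This gives
$$\mathbb E\big[\mathbf 1_{\mathcal E}\det(1+\Gamma)^{-1/2}\big]\le C^ke^{-cn}.$$
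By Hölder's inequality, $\mathbb P(\mathcal E)\le(C^ke^{-cn})^{2/3}(C^k)^{1/3}$. This is at most $e^{-cn/2}$ if $c_1$ is small. Now use (2.1). ∎

**Lemma 10.** Let $g=G^x$ and $y\ne x$, and let $T\subset[N]\setminus x$ satisfy $|T|\le6d$. Except with probability $Ce^{-cn}$,
$$\|g_{TT}\|\le Cd/n,\qquad\|g_{TT}\|_{HS}^2\le Cd^2/n,\qquad\sum_{j\in T}|g_{jy}|^2\le Cd/n.$$

*Proof.* Split $T$ into $J\le Cd/n$ blocks $T_i$ of size at most $c_1n/3$. Let $X_{ij}$ be the norm of $g$ restricted to $T_i\cup T_j\cup y$. By Lemma 9, all $X_{ij}\le K_1d/n$, except with probability $Cd^2e^{-cd}$.

For $1\le L\le d/n$ we have $\min\{d,LM\}\ge Ln$. So Lemma 9 also gives
$$\mathbb E[X_{ij}^2;\ K_1<X_{ij}\le K_1d/n]\le Ce^{-cn}.$$
By Markov's inequality, $\sum_{i,j}X_{ij}^2\le CJ^2$ and $\sum_iX_{ii}^2\le CJ$, except with probability $Ce^{-cn}$. The three quantities in the lemma are at most $(\sum X_{ij}^2)^{1/2}$, $n\sum X_{ij}^2$ and $\sum X_{ii}^2$, respectively. ∎

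**Proof of Theorem 1.** We may assume $C'n^{-1/2}\le t\le c'$, with $C'$ large and $c'$ small. It suffices to bound the deviations by $Ct$. Call an event *rare* if its probability is at most $Ce^{-ct^2n}$.

Let $g=G^x$, let $a$ be as in (2.2), and let $a'$ be an independent copy of $a$. Given its support $T$, the vector $a-a'$ consists of independent uniform signs. The set $T$ is independent of $g$, and $|T|>6d$ is rare. So Lemma 10 applies to $T$.

*Diagonal entries.* Let $U=\{j:|g_{jj}|\le Kd/n\}\subset U_0$. By (4.1), the expected number of indices $j\ne x$ outside $U$ is at most $CNe^{-cd}$. Hence, outside a rare event, all neighbours of $x$ lie in $U$, and the $\mathcal F_x$-event
$$\Omega=\{\rho_x\le C,\ U\text{ is admissible}\}$$
holds. We use (3.4) with this $U$ and bound each term.

- By Bernstein's inequality, the first sum is within $t$ of $\sigma^x$ outside a rare event. Also $|\sigma^x-m|\le\Lambda+C/M$, which Proposition 8 controls.
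- We have $\mathbb P(|\Delta|>t)\le2\mathbb E\gamma^x/t\le Ce^{-cn}$.
- On $\Omega$, Lemma 7 gives $|\Pi|\le t$, $p\sum|\zeta_j|^2\le C/M$ and $\max|\zeta_j|\le C/n$. By Bernstein's inequality, $|\sum\xi_j\zeta_j|>t$ is rare.
- Define $Q'$ like $Q$, with $a-a'$ in place of $\xi$. By Lemma 10 and the Hanson–Wright inequality, $|Q'|>t$ is rare. Also $\mathbb E[Q'\mid g,a]=Q$, and $\mathbb E[\mathbf 1_\Omega|Q'|^2]\le C/M$ by the Ward identity. The Jensen and Cauchy–Schwarz inequalities give
$$\mathbb P(\Omega,\ |Q|>2t)\le t^{-1}\mathbb E\big[\mathbf 1_\Omega(|Q'|-t)_+\big]\le\frac C{t\sqrt M}\,\mathbb P(|Q'|>t)^{1/2}.$$

So $|\Sigma_x-m|\le Ct$ outside a rare event. Since $|z+m|=1/|m|\ge1$, (2.2) gives $|G_{xx}-m|\le Ct$.

*Off-diagonal entries.* Put $\ell(a)=d^{-1/2}\sum_ja_jg_{jy}$. The $\mathcal F_x$-event $\Omega'=\{\rho_x\le C,\ |g_{yy}|\le K\}$ has rare complement. On $\Omega'$, (2.7) and the Ward identity give $\mathbb E_x|\ell(a')|^2\le C/M$. Thus $\mathbb P_x(|\ell(a')|\le t)\ge1/2$, and
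$$\mathbb P(\Omega',\ |\ell(a)|>2t)\le2\,\mathbb P(|\ell(a-a')|>t).$$
The last event is rare, by Lemma 10 and Hoeffding's inequality. Finally, $|G_{xy}|=|G_{xx}||\ell(a)|$, and $|G_{xx}|>K$ is rare. ∎

## 5. Proof of Theorem 2

Take $M=C_4\log N$, with $C_4$ large depending on $\varepsilon$. By (2.5), it suffices to show that $|G_{xx}|\le C_\varepsilon$ for all $x$ and all $E$ in an $\eta$-net. There are $O(N^2)$ such pairs. If $d\ge C_3\log N$ with $C_3$ large, this follows from Theorem 1.

Suppose then that $(1+\varepsilon)\log N\le d\le C_3\log N$. By Chernoff's bound, with probability $1-o(1)$ all degrees lie in $[c_\varepsilon\log N,C\log N]$. Fix $k$ in this range. Choose $\beta=\beta(\varepsilon)>0$ so small that $(4e\beta)^{c_\varepsilon\log N}\le N^{-3}$. Define $\lambda$ by $e^{-\lambda\alpha/2}=\beta$.

Let $W=\operatorname{Im}G^x$. By Proposition 8 and (2.3), at most $\beta N$ indices have $W_{jj}<\alpha$, except with probability $N^{-3}$. Condition on such a $W$. Let $X$ be centred Gaussian with covariance $\lambda W$, and put
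$$\varphi=\frac1{N-1}\sum_{j\ne x}e^{iX_j}.$$
Then $|\mathbb E\varphi|\le3\beta$. Also $\varphi$ is a $\sqrt{2\lambda/M}$-Lipschitz function of a standard Gaussian vector. So for $C_4$ large,
$$\|\varphi\|_k\le3\beta+C\sqrt{\lambda k/M}\le4\beta.$$

Given $\deg(x)=k$, the neighbours of $x$ are $k$ independent uniform vertices conditioned to be distinct. They are distinct with probability at least $1/2$. Therefore
$$\mathbb E_x\big[e^{-\lambda\langle a,Wa\rangle/2}\mid\deg(x)=k\big]\le2\,\mathbb E|\varphi|^k\le2(4\beta)^k.$$
So $\operatorname{Im}\Sigma_x\ge2k/(\lambda d)\ge1/C_\varepsilon$, except with conditional probability $2(4e\beta)^k\le2N^{-3}$. Now use (2.2) and a union bound. ∎

## 6. Proof of Theorem 3

The next lemma gains a factor $e^{-cd}$ for each vertex of $S$. This beats the number of connected sets through a given vertex.

**Lemma 11.** There are constants $c_2,c_3>0$ such that the following holds. Let $d\ge d_0$ and $|S|=k$, with $1\le k\le c_2M/d$. Except with probability $Ce^{-cdk}$,
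$$\langle w,\Gamma_Sw\rangle\ge c_3k\min_{y\in S}|w_y|^2\qquad\text{for all }w\in\mathbb C^S.\tag{6.1}$$

*Proof.* Let $\delta=1/100$, and let $\beta>0$ be a small constant chosen below. Put $W=\operatorname{Im}G^S$ and $v_l=W^{1/2}e_l$, so that $\sum_lv_lv_l^T=W\le1/\eta$. Call $l$ *good* if $\alpha\le|v_l|^2\le2$. By Proposition 8 and (2.3), at most $\beta N$ indices are not good, except with probability $Ce^{-cM}$. This requires $d_0$ large and $c_2$ small in terms of $\beta$. Condition on such a $W$.

Generate the edges between $S^c$ and $S$ in two stages. First select each pair independently with probability $2p$, obtaining a set $\mathcal P$. Then keep a uniformly random subset $I\subset\mathcal P$. Except with probability $2e^{-cdk}$, the size $q=|\mathcal P|$ lies in $[dk,3dk]$. Condition on $q$. For a pair $f=(l,y)$, write $v_f=v_l$.

*Step 1: the Gram matrix of $(v_f)_{f\in\mathcal P}$ has few small eigenvalues.* Reveal $\mathcal P$ in uniformly random order. At each step, any given $l$ appears with conditional probability at most $2/N$.

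Let $P$ be the projection onto the span of the earlier vectors. Call the new pair $(l,y)$ *fresh* if $l$ is good and $|Pv_l|^2\le\alpha/2$. We have $\sum_l|Pv_l|^2=\operatorname{Tr}PW\le q/\eta$. So the new pair fails to be fresh with conditional probability at most
$$\beta'=2\beta+\frac{4q}{\alpha M}\le2\beta+\frac{12c_2}\alpha.$$
Choose $\beta$ and $c_2$ so that $2(\beta')^\delta\le e^{-1}$. Then at least $(1-\delta)q$ pairs are fresh, except with probability $2^q(\beta')^{\delta q}\le e^{-q}$.

By Gram–Schmidt, the Gram matrix of the fresh vectors has determinant at least $(\alpha/2)^q$. Its trace is at most $2q$. Put $\delta_1=(\alpha/(2e^2))^{1/\delta}$. If $j$ of its eigenvalues are at most $\delta_1$, then its determinant is at most $\delta_1^je^{2q}$. Hence $j\le\delta q$.

By interlacing, the full Gram matrix has at most $2\delta q$ eigenvalues in $[0,\delta_1]$. Let $\mathcal K\subset\mathbb C^{\mathcal P}$ be the complex span of the corresponding eigenvectors. It has real dimension at most $4\delta q$, and it does not depend on $I$.

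*Step 2: few sets $I$ violate (6.1).* Put $c_3=\delta_1\delta/9$. Suppose that $w$ violates (6.1), and normalize it so that $\min_y|w_y|=1$. Define $b\in\mathbb C^{\mathcal P}$ by $b_{(l,y)}=w_y\mathbf 1_{(l,y)\in I}$. Then
$$\Big|\sum_fb_fv_f\Big|^2=d\langle w,\Gamma_Sw\rangle<c_3q.$$
So the projection $b'$ of $b$ onto $\mathcal K$ satisfies $|b-b'|^2\le\delta q/9$. Hence $|b_f-b'_f|<1/3$ for all but $\delta q$ pairs.

We have $|b_f|\ge1$ on $I$ and $b_f=0$ off $I$. Therefore $I$ differs in at most $\delta q$ elements from
$$I(b')=\{f:\max\{|\operatorname{Re}b'_f|,|\operatorname{Im}b'_f|\}>1/3\}.$$
The set $I(b')$ is determined by $4q$ affine inequalities on $\mathcal K$. By the standard bound on the number of cells of a hyperplane arrangement, it takes at most
$$\sum_{j\le4\delta q}\binom{4q}j\le(e/\delta)^{4\delta q}$$
values. Each Hamming ball of radius $\delta q$ contains at most $(e/\delta)^{\delta q}$ sets. So $I$ violates (6.1) with probability at most $(e/\delta)^{5\delta q}2^{-q}\le e^{-q/3}$. ∎

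**Proposition 12.** Let $d_0\le d\le2\log N$ and $1\le k\le c_2M/d$. Then
$$\mathbb P\Big(|G_{xx}(z)|>\frac{Cdk}{\operatorname{dist}(z,\mathcal R_k)^2}\Big)\le Ce^{-cdk}+CN^{-3}.$$

*Proof.* The constant $c$ obtained below does not depend on $C_0$. Choose $C_0=3/c$, so that $e^{-cdk_0}\le N^{-3}$. The threshold increases with $k$, so we may assume $k\le k_0$.

By Cayley's formula, the expected number of connected $j$-sets containing $x$ is at most
$$\binom{N-1}{j-1}j^{j-2}p^{j-1}\le(ed)^j.$$
Both $\Gamma_S$ and the edges leaving $S$ are independent of the edges inside $S$. So for large $d_0$, the following hold except with probability $Ce^{-cdk}+CN^{-3}$.

1. Every connected $k$-set $S\ni x$ satisfies (6.1). This follows from Lemma 11.
2. At most $3dk$ edges leave any connected set $S\ni x$ with $|S|\le k$. For a fixed set, Chernoff's bound gives failure probability at most $e^{-dk}$.
3. Every connected set $S\ni x$ with $|S|\le k$ spans at most $|S|+2$ edges. This fails with probability at most $k(ed)^k(k^2p)^4\le CN^{-3}$, because $(ed)^{k_0}\le ed\sqrt N$.

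Assume these three properties. Put $w=Ge_x$ and $h^2=\operatorname{Im}G_{xx}/(c_3k)$. Put $\delta=\operatorname{dist}(z,\mathcal R_k)$, and note that $\delta\le3$ because $0\in\mathcal R_k$. If $|w_x|\le h$, then $|G_{xx}|\le1/c_3$ and we are done.

Otherwise, let $\mathcal C$ be the component of $x$ in the subgraph induced on $\{y:|w_y|>h\}$. If $|\mathcal C|\ge k$, choose a connected $k$-set $S$ with $x\in S\subset\mathcal C$. Then (2.1) and property 1 give
$$\operatorname{Im}G_{xx}\ge\langle w_S,\Gamma_Sw_S\rangle>c_3kh^2=\operatorname{Im}G_{xx},$$
which is impossible.

So $|\mathcal C|<k$. By property 3, the spectrum of $H_{\mathcal C\mathcal C}$ lies in $\mathcal R_k$. Restrict the equation $(H-z)w=e_x$ to $\mathcal C$. Since $|w|\le h$ on the outer boundary of $\mathcal C$, property 2 gives
$$\delta|G_{xx}|\le\|(H_{\mathcal C\mathcal C}-z)w_{\mathcal C}\|\le1+3\sqrt d\,kh\le1+C\sqrt{dk|G_{xx}|}.$$
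Hence $|G_{xx}|\le Cdk/\delta^2$. ∎

**Proof of Theorem 3.** Apply Proposition 12 with $k=k_0$ and $\eta=dk_0/(c_2N)\le C\log N/N$. Take a union bound over $x$ and over $E$ in an $\eta$-net. The total failure probability is $O(1/N)$. If $|E-\lambda|\le\eta$, then $\operatorname{dist}(\lambda,\mathcal R)\le2\operatorname{dist}(z,\mathcal R)$. So (2.5) gives (1.3).

For the last claim, choose $\kappa$ so that $[-2+2\kappa,2-2\kappa]$ has semicircle mass at least $1-\varepsilon/2$. For $j=1,2$, put
$$J_j=\{E:\ |E|\le2-j\kappa,\ \operatorname{dist}(E,\mathcal R)\ge jN^{-\varepsilon/2}\}.$$
If $d_1$ is large, then $|\mathcal R|N^{-\varepsilon/2}\to0$. So $J_2$ has semicircle mass at least $1-\varepsilon/2-o(1)$.

Now take $\eta=N^{-1/2}$, and apply Proposition 8 with $t=C_1d^{-1/2}$ on an $N^{-2}$-net of energies. With probability $1-o(1)$, we get $\operatorname{Im}s_N\ge\operatorname{Im}m-Cd^{-1/2}$ for all $|E|\le2-\kappa$. An eigenvalue outside $J_1$ is at distance at least $N^{-\varepsilon/2}\gg\eta$ from $J_2$. Therefore
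$$\frac{\#\{\text{eigenvalues in }J_1\}}N\ge\frac1\pi\int_{J_2}\operatorname{Im}s_N(E+i\eta)\,dE-o(1)\ge1-\frac\varepsilon2-\frac C{\sqrt d}-o(1).$$
Apply (1.3) to the eigenvalues in $J_1$. ∎

## 7. Proof of Theorem 4

Let $\overline{\mathbb H}$ be the closed upper half-plane. For a probability measure $\nu$ on $\overline{\mathbb H}$, let $\Sigma_\nu$ be $d^{-1}$ times the sum of the points of a Poisson process with intensity $d\nu$. We need uniqueness, on the real axis, for the cavity equation of [BL].

**Lemma 13.** Let $d\ge d_0$, $|E|\le2-\kappa$ and $m=m(E+i0)$. There is at most one $\nu$ such that $E+\Sigma_\nu\ne0$ almost surely and
$$-\frac1{E+\Sigma_\nu}\sim\nu,\qquad\int\min\{|g-m|,d\}\,\nu(dg)\le C_1d^{-1/2}.\tag{7.1}$$

*Proof.* Let $\nu_0,\nu_1$ be two solutions. Put $\mu=\nu_1-\nu_0$ and $\Sigma_t=\Sigma_{\nu_0+t\mu}$ for $0\le t\le1$. By (7.1), $\nu_0+t\mu$ gives mass at least $1/2$ to $\{\operatorname{Im}g\ge4\alpha\}$. This and (7.1) yield
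$$\mathbb P(\operatorname{Im}\Sigma_t<\alpha)\le e^{-cd},\qquad\mathbb E\min\{1,|\Sigma_t-m|\}\le Cd^{-1/2}.\tag{7.2}$$

Consider Borel functions $f:\overline{\mathbb H}\to\mathbb C$ that are $C^2$ on the open half-plane $\mathbb H$. Define
$$\|f\|=\sup_{\overline{\mathbb H}}|f|+\sup_{\mathbb H}(\operatorname{Im}g)|\nabla f|+\sup_{\mathbb H}(\operatorname{Im}g)^2|\nabla^2f|,\qquad\|\mu\|_*=\sup_{\|f\|\le1}|\mu(f)|\le2.$$
Set $F(w)=f(\psi(w))$ with $\psi(w)=-1/(E+w)$, and $F(-E)=0$. We have $(\operatorname{Im}w)|\psi'|=\operatorname{Im}\psi$ and $(\operatorname{Im}w)^2|\psi''|\le2\operatorname{Im}\psi$. Hence $\|F\|\le C\|f\|$. For each $w\in\overline{\mathbb H}$, the function $g\mapsto F(w+g/d)$ has norm at most $\|F\|$.

Differentiating $\mathbb EF(\Sigma_t)$ in $t$ gives
$$\mu(f)=\mu(h_f),\qquad h_f(g)=d\int_0^1\mathbb E\big[F(\Sigma_t+g/d)-F(\Sigma_t)\big]\,dt,\qquad\|h_f\|\le Cd\|f\|.$$
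If $f$ vanishes on $\{|g|\le K\}$, then $F$ vanishes on $\{\operatorname{Im}w\ge\alpha\}$. For such $f$, (7.2) gives
$$|\mu(f)|\le Cde^{-cd}\|f\|\,\|\mu\|_*.\tag{7.3}$$

Let $\chi$ be a smooth cutoff, equal to $1$ for $|g|\le K$ and to $0$ for $|g|\ge2K$. For general $f$, split $h_f=(1-\chi)h_f+\chi h_f$, and apply (7.3) to the first part.

In the second part, the event $\{\operatorname{Im}\Sigma_t<\alpha\}$ contributes a function of norm at most $Cde^{-cd}\|f\|$. On $\{\operatorname{Im}w\ge\alpha\}$, the first two derivatives of $F$ are bounded by $C\|f\|$. For such $w$, Taylor's formula shows that
$$g\mapsto\chi(g)\Big(d\,[F(w+g/d)-F(w)]-DF(w)g\Big)$$
has norm at most $C\|f\|/d$. Here $DF(w)$ is the real-linear differential. With $b=\int\chi(g)g\,\mu(dg)$, we conclude that
$$\mu(f)=\int_0^1\mathbb E\big[DF(\Sigma_t)b;\ \operatorname{Im}\Sigma_t\ge\alpha\big]\,dt+O\big(\|f\|\,\|\mu\|_*/d\big).\tag{7.4}$$
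For large $d$, this gives $\|\mu\|_*\le C|b|$.

Now take $f(g)=\chi(g)g$. Then $DF(w)b=b/(E+w)^2$ for $\operatorname{Im}w\ge\alpha$. Since $(E+m)^{-2}=m^2$, (7.2) and (7.4) give
$$b=m^2b+O(d^{-1/2}|b|).$$
But $|1-m^2|\ge(\operatorname{Im}m)^2\ge c$. So $b=0$, and hence $\mu=0$. ∎

**Proof of Theorem 4.** From now on, $C_*$ denotes constants that may depend on $d$, $E$ and a test function.

*Step 1: a second moment bound.* Let $1/N\le\eta\le1$ and $k\ge1$. Apply Proposition 12 at the scale $\eta'=\max\{\eta,dk/(c_2N)\}$. Then use (2.4) with $\eta'/\eta\le dk/c_2$. Since $E$ is nonresonant,
$$\mathbb P\big(|G_{xx}(E+i\eta)|>C_*k^236^k\big)\le Ce^{-cdk}+CN^{-3}.$$
If $\eta'>1$, this event is empty, because $|G_{xx}|\le N$. Sum over $k$, using $|G_{xx}|\le N$ again. For large $d_0$ we obtain
$$\mathbb E|G_{xx}(E+i\eta)|^2\le C_*.\tag{7.5}$$

*Step 2: limit points solve (7.1).* Let $z=E+i\eta_N$ and $\nu_N=N^{-1}\sum_x\delta_{G_{xx}(z)}$. By (7.5), these random measures form a tight sequence. By Proposition 8, every subsequential limit $\nu$ almost surely satisfies the inequality in (7.1).

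Fix a real $f\in C_c^\infty(\mathbb C)$, and put $f(\infty)=0$. The function $F_z(w)=f(-1/(z+w))$ is bounded and Lipschitz, uniformly in $z$. Let $\pi_j$ be independent Poisson($p$) variables, and put
$$\Phi=\mathbb E_\pi F_z\Big(d^{-1}\sum_j\pi_jG_{jj}\Big).$$
This is the expectation of $F_z(\Sigma_{\nu_N})$ given $\nu_N$. Its analogue $\Phi^x$ for $G^x$ satisfies $|\Phi-\Phi^x|\le C_*/M$, as in (2.3).

We can couple $a$ and $(\pi_j)_{j\ne x}$ so that they differ with probability at most $Np^2$. By the Ward identity, the off-diagonal part of $\Sigma_x$ has conditional $L^1$ norm at most
$$\frac{p^2}d\sum_{j,l}|G^x_{jl}|\le d\,\big(\langle\operatorname{Im}\rangle^x/M\big)^{1/2}.$$
Since $f(G_{xx})=F_z(\Sigma_x)$, it follows that
$$\big|\mathbb E_x[f(G_{xx})-\Phi]\big|\le R_x:=C_*\Big(M^{-1}+\big(\langle\operatorname{Im}\rangle^x/M\big)^{1/2}\Big).$$
By (7.5) and (2.3), $\|R_x\|_2\to0$.

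Apply Lemma 5 with $r=2$, $b=0$, $Y_x=\pm(f(G_{xx})-\Phi)$ and $Z=\pm(\nu_N(f)-\Phi)$. It gives $\nu_N(f)-\Phi\to0$ in $L^2$. The map $(z,\nu)\mapsto\mathbb EF_z(\Sigma_\nu)$ is continuous for the weak topology. So almost every realization of $\nu$ satisfies
$$\nu(f)=\mathbb Ef\big(-1/(E+\Sigma_\nu)\big)$$
for a countable dense family of $f$. As $\nu$ has mass one, $E+\Sigma_\nu\ne0$ almost surely, and (7.1) holds.

*Step 3: conclusion.* By Lemma 13, $\nu_N$ converges in probability to a deterministic measure $\nu_E$, which does not depend on the sequence $\eta_N$. By (7.5),
$$s_N(E+i\eta_N)\to s_*:=\int g\,\nu_E(dg)\quad\text{in }L^1.$$
By (7.1), $\operatorname{Im}s_*\ge\operatorname{Im}m-C_1d^{-1/2}>0$.

The argument also works along any subsequence of $N$. Given $\eta^{(j)}\to0$, choose $N_j$ growing so fast that $N_j\eta^{(j)}\to\infty$ and
$$\mathbb Es_{N_j}(E+i\eta^{(j)})-s_d(E+i\eta^{(j)})\to0.$$
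Then $s_d(E+i\eta^{(j)})\to s_*$. Hence $s_d(E+i0)$ exists and equals $s_*$. ∎

## References

- [AB] A. Arras, C. Bordenave, *Existence of absolutely continuous spectrum for Galton–Watson random trees*, Comm. Math. Phys. (2023).
- [ADK1] J. Alt, R. Ducatez, A. Knowles, *Delocalization transition for critical Erdős–Rényi graphs*, Comm. Math. Phys. 388 (2021).
- [ADK2] J. Alt, R. Ducatez, A. Knowles, *The completely delocalized region of the Erdős–Rényi graph*, Electron. Commun. Probab. 27 (2022).
- [BHY] R. Bauerschmidt, J. Huang, H.-T. Yau, *Local Kesten–McKay law for random regular graphs*, Comm. Math. Phys. (2019).
- [BKY] R. Bauerschmidt, A. Knowles, H.-T. Yau, *Local semicircle law for random regular graphs*, Comm. Pure Appl. Math. (2017).
- [BL] C. Bordenave, M. Lelarge, *Resolvent of large random graphs*, Random Structures Algorithms 37 (2010).
- [BLM] S. Boucheron, G. Lugosi, P. Massart, *Concentration Inequalities*, Oxford University Press, 2013.
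- [C] S. Chatterjee, *Stein's method for concentration inequalities*, Probab. Theory Related Fields 138 (2007).
- [EKYY] L. Erdős, A. Knowles, H.-T. Yau, J. Yin, *Spectral statistics of Erdős–Rényi graphs I: Local semicircle law*, Ann. Probab. 41 (2013).
- [HK] J. Henheik, A. Knowles, *Bernoulli flow for Erdős–Rényi graphs*, arXiv:2609.15566.
- [HKM] Y. He, A. Knowles, M. Marcozzi, *Local law and complete eigenvector delocalization for supercritical Erdős–Rényi graphs*, Ann. Probab. 47 (2019).
- [HY] J. Huang, H.-T. Yau, *Spectrum of random d-regular graphs up to the edge*, Comm. Pure Appl. Math. (2024).
- [JL] P. Jung, J. Lee, *Delocalization and limiting spectral distribution of Erdős–Rényi graphs with constant expected degree*, Electron. Commun. Probab. 23 (2018).
- [RV] M. Rudelson, R. Vershynin, *Hanson–Wright inequality and sub-Gaussian concentration*, Electron. Commun. Probab. 18 (2013).
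- [S] J. Salez, *Every totally real algebraic integer is a tree eigenvalue*, J. Combin. Theory Ser. B 111 (2015).
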